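# A $C^0$ counterexample to the Conley conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every standard symplectic torus of dimension at least four carries a Hamiltonian homeomorphism with exactly one periodic point. The same holds for every closed simply connected symplectic manifold of dimension at least four, and for products with surfaces. The homeomorphism is smooth away from that point, and every orbit accumulates on it. This answers a question of Buhovsky, Humilière and Seyfaddini.

## 1. Introduction

Conley conjectured that every Hamiltonian diffeomorphism of a standard torus has infinitely many periodic points. This was proved by Franks–Handel for surfaces of positive genus [FH], by Hingston for tori [Hi], and by Ginzburg for symplectically aspherical manifolds [Gi]. It holds whenever no sphere class has both positive area and positive Chern number [GG].

On surfaces no smoothness is needed. Le Calvez proved the conjecture for Hamiltonian homeomorphisms [LC]. In genus at least two, Prasad [Pr] and Guihéneuf–Le Calvez–Passeggi [GLP] extended it to area-preserving homeomorphisms with rational rotation direction. Prasad asked for an analogue for diffeomorphisms in higher dimensions; see [ABF] for recent results on nondegenerate smooth maps.

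For homeomorphisms in dimension at least four, the best known result is due to Buhovsky, Humilière and Seyfaddini [BHS]: every closed connected symplectic manifold carries a Hamiltonian homeomorphism with a single *fixed* point. Their construction does not control higher periods, and they call the Conley conjecture "the most prominent open question" of the subject [BHS, §1.3]. The recent smooth examples with one or two fixed points [JY] also concern period one only. To my knowledge the question has remained open. We answer it negatively.

We use the restrictive definition of Oh and Müller [OM]. A *Hamiltonian homeomorphism* is the time-one map of an isotopy of homeomorphisms which is a uniform limit of Hamiltonian isotopies with uniformly convergent Hamiltonians. These maps form a group, contained in the $C^0$-closure of the Hamiltonian diffeomorphisms.

**Theorem A.** *Let $M=N\times\Sigma_1\times\dots\times\Sigma_r$, $r\ge0$, be the symplectic product of a closed simply connected symplectic manifold $N$ (possibly a point) and closed connected surfaces. If $\dim M\ge4$, there are a point $p\in M$ and a Hamiltonian homeomorphism $f$ of $M$ such that:*

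1. *$f(p)=p$, and $f$ is a smooth symplectomorphism of $M\setminus\{p\}$;*
2. *every orbit visits every neighbourhood of $p$ with bounded gaps.*

*In particular, $p$ is the only periodic point of $f$, and $\{p\}$ is its only minimal set.*

This covers standard tori, products of surfaces, K3 surfaces and all simply connected Calabi–Yau manifolds. The method also gives non-Hamiltonian examples.

**Theorem B.** *Let $d\ge4$ be even.*

1. *For each $v\in\mathbb Q^d$, the translation by $v$ of the standard torus $\mathbb T^d$ can be composed with a Hamiltonian homeomorphism so as to have finitely many periodic points.*
2. *Every symplectomorphism of a closed simply connected $d$-manifold can be composed with a Hamiltonian homeomorphism so as to have exactly one periodic point.*

Thus a rational rotation vector does not force infinitely many periodic points of homeomorphisms in higher dimensions. We do not treat arbitrary fundamental groups, or Prasad's question for smooth maps.

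**Idea of the proof.** We construct smooth maps all of whose orbits meet a shrinking neighbourhood $B$ of $p$. Each map is obtained from the previous one by a modification supported in $B$. The induction maintains a flexibility property: any path can be turned into any other, with matching endpoints, by iterating the map and making homotopies inside $B$.

Such homotopies can be realized by modifications near two-dimensional sets, which each orbit meets rarely (§4). Finitely many of them pass flexibility to a smaller set (§5). Others create channels along which a conjugation drags a piece of every orbit towards $p$ (§6).

The symplectic input is the $h$-principle for curves of [BHS]. Section 6 uses Katok's idea of transporting small cubes [Ka]. The use of towers and of boundaries that orbits rarely meet is inspired by [BC] and [Li].

## 2. Preliminaries

Let $M$ be closed, connected and symplectic, of dimension $d\ge4$. Write $\mathrm{Ham}_c(U)$ for the group of time-one maps of Hamiltonians compactly supported in $U$. A construction yields a *cheap* element of this group if the sup norm of such a Hamiltonian can be kept below any bound prescribed in advance.

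### Cut maps

Let $X$ be a compact, simply connected $d$-manifold with corners. Let $\pi:X\to M$ be an immersion which maps the interior diffeomorphically onto an open set $\Omega$ and maps $\partial X$ onto $M\setminus\Omega$. We identify the interior with $\Omega$. A symplectomorphism $f$ of $M$, together with $\pi$ and a point $p\in\Omega$, is a *cut map* if:

- $f(p)=p$, $f(\Omega)=\Omega$, and $f|_\Omega$ extends to a homeomorphism of $X$, also written $f$;
- all fixed points of all iterates of $f$ in $M$ are nondegenerate;
- each point of $X$ over a periodic point has the same period as that point.

There are then finitely many orbits of each period. For simply connected $M$ we will take $X=M$. For a torus, $X$ will be a cube.

Give $X$ a Riemannian length metric. A *path* is a continuous map $[0,1]\to X$, and closeness of paths is uniform. A subset of $X$ *lies in* $U\subset M$ if its projection does.

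A finite family of paths from periodic points to $p$ is *generic* if they project to smooth embedded arcs and all iterates of their interiors are pairwise disjoint. The interiors then contain no periodic points. A small perturbation achieves this, since $1+1<d$.

We use the following standard local form of the Kupka–Smale theorem [Ro]. It holds because the perturbation needed for an orbit can be made near any one of its points.

**(KS)** Let $\phi$ be a symplectomorphism and $U$ an open set. For a generic Hamiltonian $H$ vanishing to infinite order outside $U$, every periodic orbit of $\phi_H^1\phi$ meeting $U$ is nondegenerate for all iterates.

### Hitting sets

Fix a cut map $f$. A set is *hitting* if it meets every orbit. By compactness, an open hitting set has a compact subset that meets every $L$ consecutive points of every orbit, for some $L$.

A set is *negligible* if each orbit visits it at only finitely many times. An open hitting set remains hitting when a negligible set is removed.

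**Lemma 2.1.** *Let $T\subset M$ be open and let $Y\Subset T$ be a countable union of submanifolds of positive codimension. There are arbitrarily $C^\infty$-small $\theta\in\mathrm{Ham}_c(T)$ with $\theta(Y)$ negligible.*

*Proof.* Hamiltonian flows move finitely many distinct points independently, so Sard's and Baire's theorems apply. For generic $\theta$, the set $\theta(Y)$ misses the countably many periodic points. Also, no tuple of $d+1$ distinct points of $\theta(Y)$ has the form $(x,f^{j_1}x,\dots,f^{j_d}x)$. Indeed, tuples in $Y$ have at most $d^2-1$ parameters, and each such condition has codimension $d^2$. ∎

### Two lemmas on paths

A subset of $\Omega$ is *thin* if it is a finite union of smooth images of closed squares. Since $d\ge4$, thin sets are nowhere dense and disconnect no connected open subset of $X$ or $M$.

**Lemma 2.2.** *Let $\Lambda$ be thin, $F\subset X\setminus\Lambda$ compact and $\varepsilon>0$. There is a compact set $F'$ with $F\subset F'\subset X\setminus\Lambda$ such that every path is $\varepsilon$-close to a path in $F'$. Any endpoint already in $F'$ can be kept.*

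*Proof.* Cover $X$ by finitely many connected open sets $O_i$ of diameter less than $\varepsilon$. Write $F=\bigcup F_i$ with $F_i\subset O_i$ compact. Choose $x_{ij}=x_{ji}\in(O_i\cap O_j)\setminus\Lambda$ whenever $O_i$ meets $O_j$. Let $G_i\subset O_i\setminus\Lambda$ be compact and path-connected, containing $F_i$ and all $x_{ij}$. Put $F'=\bigcup G_i$.

Cut a given path into pieces contained in sets $O_i$, using $O_i$ at an endpoint that lies in $G_i$. Replace the division points by the corresponding $x_{ij}$, and the pieces by paths in the corresponding $G_i$. ∎

**Lemma 2.3.** *Let $\beta$ be a smooth embedding of a compact $1$-manifold in $\Omega$, let $I$ be a closed interval in the interior of its domain, and let $W\subset\Omega$ be open. Suppose $\beta|_I$ is homotopic in $W$, relative to endpoints, to $\beta'$. Then there is a cheap $h\in\mathrm{Ham}_c(W)$ with $h\beta=\beta$ outside $I$ and $h\beta|_I$ arbitrarily close to $\beta'$.*

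*Proof.* We use the following part of the $h$-principle for curves [BHS, §2.2]. Suppose two embedded arcs in a symplectic manifold $W$ of dimension at least four agree near their ends and are homotopic, relative to the ends, by a homotopy of zero symplectic area. Then one is carried to the other by the flow $\varphi^t$ of a compactly supported Hamiltonian that vanishes near the endpoints and has arbitrarily small sup norm.

Approximate $\beta'$ by an embedded arc that agrees with $\beta$ near $\partial I$ and misses the remainder of $\beta$. Insert a small spiral to make the area of the homotopy zero, and apply this result. Since $2+1<d$, composing with a $C^\infty$-small Hamiltonian loop makes the moving part of $\varphi^t\beta(I)$ miss the remainder of $\beta$ for all $t$. Now cut off the Hamiltonian near that moving part. ∎

## 3. The inductive statement, and proofs of the theorems

Let $V\subset M$ be open. Write $\gamma\sim_V\gamma'$ if there are a homotopy from $\gamma$ to $\gamma'$ relative to endpoints and a compact set $I\subset[0,1]$ such that the track of $s$ lies in $V$ for $s\in I$ and is constant for $s\notin I$. This is an equivalence relation. Since $X$ is a Euclidean neighbourhood retract, straight-line homotopies give the following.

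**(∗)** For each compact $A\subset X$ lying in $V$ there is $r>0$ with this property. If $\gamma,\gamma'$ are $r$-close, have the same endpoints, and agree outside a compact set that $\gamma$ maps within $r$ of $A$, then $\gamma\sim_V\gamma'$.

A *$V$-film* of length $n$ for $f$ is a sequence of paths $\gamma_0,\dots,\gamma_n$ with $f\gamma_{j-1}\sim_V\gamma_j$. We then write $\gamma_0\Rightarrow_n\gamma_n$. The endpoints of a film follow true orbits, so films can be concatenated in the path parameter as well as in time.

The pair $(f,V)$ is *$m$-flexible* if $\gamma\Rightarrow_m\gamma'$ whenever $f^m\gamma$ and $\gamma'$ have the same endpoints.

For an open set $B\ni p$, let $C(f,B)\subset M$ be the component of $p$ in $B\cap f^{-1}B$. Call $(f,B)$ *good* if $f$ is a cut map and, for some $m\ge1$:

- **(G1)** $(f,B)$ is $m$-flexible;
- **(G2)** $C(f,B)$ is hitting;
- **(G3)** for each orbit of period $k<15m^2$ there is a path $\gamma$ in $C(f,B)$, from a point over that orbit to $p$, with a $B$-film $\gamma\Rightarrow_k\gamma$.

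If $(f,B)$ is good, so is $(f^{-1},B)$. Indeed, a film $\gamma_0,\dots,\gamma_n$ for $f$ gives the film $f\gamma_n,\dots,f\gamma_0$ for $f^{-1}$, and $C(f^{-1},B)=fC(f,B)$.

**Proposition 3.1.** *Let $(f,B)$ be good and let $B'\subset B$ be an open neighbourhood of $p$. There is a cheap $h\in\mathrm{Ham}_c(B)$ such that $(hf,B')$ is good, with the same $p$ and a possibly different $\pi$.*

This is proved in §§4–7. We first deduce the theorems.

**Theorem 3.2.** *For every cut map $f_0$ there are Hamiltonian homeomorphisms $P,Q$ such that $f=P^{-1}f_0Q$ has properties 1 and 2 of Theorem A.*

*Proof.* Since $X$ is simply connected, $(f_0,M)$ is good with $m=1$. Put $B_0=M$. We construct good pairs $(f_i,B_i)$ with $f_i=P_i^{-1}f_0Q_i$. Here $P_i,Q_i$ are the ends of Hamiltonian isotopies $P_i^t,Q_i^t$, initially trivial.

Given stage $i$, choose a neighbourhood $B_{i+1}\subset B_i$ of $p$ such that $B_{i+1}$, $P_i^t(B_{i+1})$ and $Q_i^t(B_{i+1})$ have diameter less than $2^{-i}$ for all $t$. Apply Proposition 3.1 to $f_i$ if $i$ is even, and to $f_i^{-1}$ if $i$ is odd. It gives an isotopy $h_i^t$ supported in $B_i$, with Hamiltonian of norm less than $2^{-i}$ and with $h_i^1(p)=p$. Multiply $P_i^t$ on the right by $(h_i^t)^{-1}$ if $i$ is even, and do this to $Q_i^t$ if $i$ is odd.

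The alternation gives convergence. For odd $i$ we have $P_{i+1}^t=P_i^t$. So for all $n>i$, the map $(P_i^t)^{-1}P_n^t$ is supported in $B_{i+1}$. Hence $P_n^t$ and its inverse are within $2^{-i}$ of $P_i^t$ and its inverse. The Hamiltonians of successive isotopies differ by less than $2^{-i}$. Thus $P_n$ converges to a Hamiltonian homeomorphism $P$. It fixes $p$ and equals $P_i$ outside $B_i$. The same holds for $Q$, which proves property 1.

For each $i$ we have $f=af_ib$, where $a,b$ are the identity outside $B_i$. An $f$-orbit avoiding $B_i$ would therefore be an $f_i$-orbit, contrary to (G2). So each $B_i$ is hitting for $f$, which gives property 2. ∎

*Proof of Theorem A.* We construct a cut map on each factor and take the product. On $N$, take $X=N$ and a generic Hamiltonian diffeomorphism with a fixed point. Sphere factors may be absorbed into $N$.

On a surface $\Sigma$ of genus $g\ge1$, let $\Gamma$ be a chain of $2g$ simple closed curves, with consecutive curves crossing once. Cutting along $\Gamma$ gives a polygon. Choose a Morse function $H$ vanishing on $\Gamma$. For this, take $H=xy$ near each crossing and $H=a(x)y$ along each edge $\{y=0\}$, where $a$ has simple zeros, and extend generically.

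The time-$t$ map of $H$, for small $t>0$, lifts to the polygon. Its periodic points on $\Gamma$ are the saddles of $H$ there, and their lifts are fixed. An extremum of $H$ gives a nondegenerate fixed point off $\Gamma$. A small perturbation by (KS), with $U=\Sigma\setminus\Gamma$, yields a Hamiltonian cut map. Now apply Theorem 3.2 to the product. ∎

*Proof of Theorem B.* (1) The standard form is rational on the lattice $\Lambda=\mathbb Z^d+\mathbb Zv$. By the normal form of integral alternating forms, $\mathbb R^d/\Lambda$ is a symplectic product of two-tori. Take $f$ on it from Theorem A. Lifting its isotopy gives a Hamiltonian homeomorphism $\tilde f$ of $\mathbb T^d$. The map $\tilde f+v$ covers $f$, so its periodic points lie in the finite fibre over $p$.

(2) A Hamiltonian isotopy and (KS) turn the given map into a cut map with $X=M$. Apply Theorem 3.2, and recall that symplectomorphisms normalize the group of Hamiltonian homeomorphisms. ∎

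## 4. Realizing films

Extend a film of length $n$ to all $j\in\mathbb Z$ by setting $\gamma_j=f\gamma_{j-1}$ for $j\notin[1,n]$. In particular, a film can be regarded as having any greater length.

**Proposition 4.1.** *Let $f$ be a cut map, $(\gamma_j^a)$ finitely many $B$-films of length $n$, $\varepsilon>0$ and $J\ge n$. There are a thin set $\Delta\subset B\cap\Omega$ and $\eta>0$ such that:*

**(R1)** *$\Delta$ misses all periodic points and the orbits of the endpoints of the films.*

*Moreover, for every sufficiently small $\kappa>0$ there is a cheap $h\in\mathrm{Ham}_c(K)$, where $K$ is the $\kappa$-neighbourhood of $\Delta$, such that $f'=hf$ is a cut map and:*

**(R2)** *There are paths $\beta^a$ such that, for $|j|\le J$, the path $f'^j\beta^a$ is $\varepsilon$-close to $\gamma_j^a$ and has the same endpoints. If also $j\notin[1,n]$, its distance from $\Delta$ exceeds $\eta$.*

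**(R3)** *Every $\eta$-pseudo-orbit of $f'$ in $X$ with at most $J$ terms has at most $2n$ terms at distance less than $\eta$ from $\Delta$.*

The bound $2n$ is independent of $J$ and of the number of films. This is what makes the induction close.

*Proof.* **One rectangle per film.** After a small reparametrization, each film is constant in $s$ near $s=0$ and $s=1$. For its $j$-th homotopy choose a finite union of closed intervals $I_j\subset(0,1)$ such that the tracks over $I_j$ lie in $B$ and the other tracks are constant. Choose a smooth $\chi_j:[0,1]\to[0,1]$ that is positive exactly on the interior of $I_j$. Put
$$\tau_j=\chi_1+\dots+\chi_j,\qquad S_j=\{(s,t):s\in I_j,\ \tau_{j-1}(s)\le t\le\tau_j(s)\}.$$
Pull the $j$-th homotopy back by $f^j$ and stack the results. This gives a continuous $u:[0,1]\times[0,n]\to X$ with
$$u(s,\tau_j(s))=f^{-j}\gamma_j(s),\qquad f^ju(S_j)\subset B.$$
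Regard all the films as one map $u$ on a disjoint union of rectangles. Replace $u$ by a very close generic smooth map into $\Omega$, and put $\Delta=\bigcup_j f^ju(S_j)\subset B$. Generically (R1) holds, $u$ misses all periodic points, and $u$ is an immersion with finitely many double points.

**General position.** A *coincidence* is a triple $(a,a',i)$ with $a\ne a'$ and $u(a)=f^iu(a')$. A *fibre* is a vertical segment $\Phi=\{s\}\times[0,n]$. We claim that, generically:

(i) no coincidence has $a$ on the graph of some $\tau_j$, or has $a,a'$ in one fibre;

(ii) for each fibre $\Phi$ there is at most one coincidence with $a\in\Phi$.

In (i) there are three parameters and $d$ conditions. For (ii), consider two coincidences whose first points share a fibre. If they involve three or four distinct points, there are at most seven parameters and $2d\ge8$ conditions. If they involve two points, they contradict (i) or produce a periodic point in the image of $u$. The claim follows from multijet transversality.

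Consequently, each curve $f^iu(\Phi)$ meets $f^{i'}u(\Phi')$ for at most one pair $(i',\Phi')\ne(i,\Phi)$.

**Choice of $\eta$.** An *$\eta$-move* either displaces a point by at most $\eta$, or moves it within the closed $\eta$-neighbourhood of a single curve $f^ju(\Phi)$ with $1\le j\le n$. Consider sequences $z_1,\dots,z_J$ in which $z_i$ is obtained from $fz_{i-1}$ by $5n+2$ such moves. For small $\eta$, at most $2n$ terms are within $\eta$ of $\Delta$.

Otherwise compactness gives such a sequence with $\eta=0$ and with $2n+1$ terms in $\Delta$. Pull the points at time $i$ back by $f^i$. The pulled-back point changes only by moving within curves $f^{j-i}u(\Phi)$, and it lies on such a curve whenever $z_i\in\Delta$. All these curves form a connected chain, so they involve at most two pairs $(j-i,\Phi)$. Since $1\le j\le n$, at most $2n$ times $i$ occur. This is a contradiction.

**Construction of $h$.** Cover $I_j$ by short closed subintervals, each meeting at most two others and with no triple overlaps. Split $\chi_j$ accordingly by a partition of unity. If the intervals are short enough, the strip over each contains at most one fibre with a double point. By (ii), the image of each strip then meets the images of at most four others. So the strips of all the films can be coloured with five colours, in such a way that strips of one colour have disjoint images.

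Let $\beta_0$ be the restriction of $u$ to the graph of $\tau_0=0$. It is an embedding by (i). Raise the graph from $\tau_{j-1}$ to $\tau_j$ by adding the summands of $\chi_j$, colour by colour. Follow each addition by Lemma 2.3, with $W$ a small neighbourhood of the image of the part of $S_j$ in that strip.

The lemma applies when the current embedding is close enough to the restriction of $u$ to the current graph, and it adds an arbitrarily small error. Choosing the finitely many tolerances backwards, we obtain embeddings $\beta_j=\tilde h_j\beta_{j-1}$ arbitrarily close to $u(\cdot,\tau_j(\cdot))$. Maps of one colour have disjoint supports. Hence $h_j=f^j\tilde h_jf^{-j}$ is cheap, is supported near $f^ju(S_j)$, and acts on each point by five $\eta$-moves.

Put $h=h_n\cdots h_1$. By (i), with small supports, $h_i$ does not move $f^j\beta_l$ for any $l$ when $i\ne j$ and $|j|\le J$. Therefore $(hf)^j\beta_0=f^j\beta_j$, where $\beta_j=\beta_0$ for $j<0$ and $\beta_j=\beta_n$ for $j>n$.

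Join the ends of $\beta_0$ to the original endpoints by short paths that miss $f^{-j}\Delta$ for $|j|\le J$ and are independent of $\kappa$. Reparametrize near the ends. This gives (R2). Its last assertion follows from (i), after decreasing $\eta$ by an amount independent of $\kappa$.

Finally apply (KS), with a very small perturbation, in an open set $K'\Subset K$ containing the support. Periodic orbits missing $K'$ are nondegenerate orbits of $f$, so $f'$ is a cut map. This perturbation and the pseudo-orbit error account for the two remaining moves, which proves (R3). ∎

To *realize* a list of films means to apply this proposition with $\varepsilon$ small, $J$ large, and then $\kappa<\eta/2$ small. Call a point *far* if its distance from $\Delta$ is at least $\eta$. Put
$$\Delta_q=\bigcup_{j=1}^q f^{-j}\Delta,\qquad F_q=\{x\in X:f^jx\text{ is far for }1\le j\le q\}.$$
If $f'z$ is far, then $f'z=fz$. On any compact set disjoint from $\Delta_q$ and chosen before $\kappa$, we have $f'^j=f^j$ for $0\le j\le q$.

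**Corollary 4.2.** *A realization can be chosen with the following properties, for any data fixed before $J$.*

(a) *$f$ and $f'$ have the same periodic orbits up to a given period.*

(b) *A set meeting every $L$ consecutive points of each $f$-orbit meets every $(2n+1)L$ consecutive points of each $f'$-orbit.*

(c) *If $(f,B)$ is $m$-flexible, then $(f',B)$ is $(4n+1)m$-flexible.*

(d) *Let $O_a\subset M$ be finitely many connected open sets with hitting union, and let $q\ge1$. There are connected open $O_a'\subset O_a$, with union hitting for $f'$, on which $f'^j=f^j$ for $0\le j\le q$. They can contain any finite subsets of $O_a\setminus\Delta_q$ chosen before $\kappa$.*

*Proof.* (a) By (R3), an $f'$-orbit of period at most $J/(2n+1)$ consists of far points, so it is an $f$-orbit. The converse follows from (R1).

(b) One of any $2n+1$ consecutive blocks of length $L$ consists of far points.

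(c) One of any $4n+1$ consecutive blocks of length $m$ is far for both endpoint orbits. During that block $hf\gamma\sim_Bf\gamma$, so films for $f$ are films for $f'$. Outside the block, just iterate $f'$.

(d) Choose compact $A_a\subset O_a$ whose union meets every $L$ consecutive points of each $f$-orbit. Each $f'$-orbit has $L+q$ consecutive far points. It therefore meets one of the compact sets $A_a\cap\pi(F_q)\subset O_a\setminus\Delta_q$. Take connected open $O'_a\Subset O_a\setminus\Delta_q$ containing these sets and the prescribed points. ∎

## 5. Passing flexibility to a smaller set

Given $m$ and $L$, put
$$w=2L+m,\qquad c=(2m+1)L,\qquad q=2c+2w,\qquad \Psi(m,L)=(4m+1)q.$$

**Proposition 5.1.** *Let $f$ be a cut map with $(f,B)$ $m$-flexible. Let $V$ be an open set meeting every $L$ consecutive points of each orbit. There is a finite list of $B$-films of length $m$ such that realizing it, together with any other finitely many $B$-films of length $m$, makes $(f',V)$ $\Psi(m,L)$-flexible.*

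*Proof.* Choose a compact $A\subset X$ lying in $V$ and $r>0$ such that (∗) holds and every $r$-pseudo-orbit of $f$ with $L$ terms meets $A$. Below, $\Rightarrow$ refers to $V$-films for $f'$. The constants $\delta$ and $\delta'$ depend only on $f,V,m,L$.

**Step 1: small changes.** *There is $\delta>0$ such that, for each compact $F\subset X\setminus\Delta_L$ and small $\kappa$, any two $\delta$-close paths $\alpha,\alpha'$ in $F$ with the same endpoints satisfy $\alpha\Rightarrow_Lf^L\alpha'$.*

Enlarge $F$ to $F'\subset X\setminus\Delta_L$ by Lemma 2.2, with tolerance $\delta$. Divide $[0,1]$ into intervals $E$ with $\operatorname{diam}\alpha(E)<\delta$. Assign to each a time $j(E)\in[1,L]$ at which $f^{j(E)}\alpha(E)$ meets $A$.

Start with $\alpha_0=\alpha$. Obtain $\alpha_j$ from $\alpha_{j-1}$ by substituting $\alpha'$ on the intervals with $j(E)=j$. On each neighbouring interval with $j(E)>j$, restore continuity using a path in $F'$ that is $\delta$-close to a minimizing geodesic.

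All the $\alpha_j$ lie in $F'$ and are $10\delta$-close to $\alpha$, and $\alpha_L=\alpha'$. For small $\delta$, (∗) gives $f^j\alpha_{j-1}\sim_Vf^j\alpha_j$. Since $f'^j=f^j$ on $F'$ for $j\le L$, the paths $f^j\alpha_j$ form the required film.

**Step 2: paths of bounded complexity.** Let $\mathcal E$ be the compact set of paths with Lipschitz constant at most $2\operatorname{diam}X$. Take $\delta'$ much smaller than $\delta$. Consider pairs $(\alpha,\alpha')$ of paths, each within $\delta'$ of $\mathcal E$, such that $f^w\alpha$ and $\alpha'$ have the same endpoints.

These pairs have a finite $3\delta'$-net $(\alpha_a,\alpha_a')$. Our list consists of one $B$-film of length $m$ from $f^L\alpha_a$ to $f^{-L}\alpha_a'$ for each $a$.

*For each compact $F\subset X\setminus\Delta_w$ and small $\kappa$, every such pair with $\alpha$ and $f^{-w}\alpha'$ in $F$ satisfies $\alpha\Rightarrow_w\alpha'$.*

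Choose a nearby pair in the net and put $\beta=f'^{-L}\beta^a$. By (R2), $\beta$ is close to $\alpha_a$, the path $f'^{L+m}\beta$ is close to $f^{-L}\alpha_a'$, and both lie in $F_L$.

Join the endpoints of $\beta$ to those of $\alpha$ by paths of diameter at most $5\delta'$. By (R1) and Lemma 2.2, these can be taken in a fixed compact subset of $X\setminus\Delta_w$. Incorporate them into $\beta$ on very short parameter intervals.

For small $\delta'$ and $\varepsilon$, the path $\beta$ is $\delta$-close to $\alpha$, and $f'^{L+m}\beta$ is $\delta$-close to $f^{-L}\alpha'$. All four paths lie in a fixed compact subset of $X\setminus\Delta_L$. Using Step 1 twice,
$$\alpha\Rightarrow_Lf'^L\beta\Rightarrow_mf'^{L+m}\beta\Rightarrow_L\alpha'.$$

**Step 3: moving an arbitrary path off the modification.** Choose $\tau<\min(\eta/2,r,\delta')$ so that $f$ sends $\tau$-close points to $r$-close points. Enlarge $F_q$ to a compact $F'\subset X\setminus\Delta_q$ such that each $f^jF'$, $0\le j\le q$, has the property of Lemma 2.2 with tolerance $\tau/2$.

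*Every path $\gamma$ with endpoints in $F_q$ satisfies $\gamma\Rightarrow_c\alpha$ for some path $\alpha$ in $f^cF'$.*

We construct a film $\gamma_j$ and increasing finite unions $D_j$ of closed intervals with $\gamma_j(D_j)\subset f^jF'$. Start with $\gamma_0=\gamma$ and $D_0=\{0,1\}$.

Put $\beta_j=f'\gamma_{j-1}$, so that $\beta_j(D_{j-1})\subset f^jF'$. Choose a finite union of closed intervals $I\supset\beta_j^{-1}(A)$ on which $\beta_j$ is within $r/2$ of $A$. On the closure of each component of $I\setminus D_{j-1}$, replace $\beta_j$ by a nearby path in $f^jF'$, keeping endpoints whose parameters belong to $D_{j-1}$. At the other endpoints, restore continuity on tiny adjacent intervals. The resulting $\gamma_j$ is $\tau$-close to $\beta_j$, and $\beta_j\sim_V\gamma_j$ by (∗). Put $D_j=D_{j-1}\cup I$.

For each $s$, the sequence $\gamma_j(s)$ is an $\eta$-pseudo-orbit of $f'$. By (R3), it is far at $L$ consecutive times in $[1,c]$. At those times $\beta_j(s)\notin K$, so $\beta_j(s)=f\gamma_{j-1}(s)$. These points $\beta_j(s)$ form an $r$-pseudo-orbit of $f$, so one of them lies in $A$. Hence $D_c=[0,1]$, as required.

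The construction also runs backwards: perturb $\gamma_j$ to $\beta_j$ near $\gamma_j^{-1}(A)$, and put $\gamma_{j-1}=f'^{-1}\beta_j$. The same pseudo-orbit argument shows that every path $\gamma'$ with endpoints in $f^qF_q$ satisfies $\alpha'\Rightarrow_c\gamma'$ for some path $\alpha'$ in $f^{q-c}F'$.

**Step 4: conclusion.** By (R3), one of any $4m+1$ consecutive blocks of length $q$ is far for both endpoint orbits. So it suffices to prove $\gamma\Rightarrow_q\gamma'$ when $\gamma$ has endpoints in $F_q$ and $\gamma'$ has the endpoints of $f^q\gamma$. By Step 3, it remains to prove $\alpha\Rightarrow_{2w}\alpha'$.

Divide $[0,1]$ into an even number of equal intervals, at points $s_i$. Take the division so fine that $\alpha$ and $\alpha'$ vary by less than $\delta'$ on any two adjacent intervals. Choose a path $\mu$ in $f^{c+w}F'$ with
$$\mu(s_i)=f^w\alpha(s_i)\quad(i\text{ even}),\qquad \mu(s_i)=f^{-w}\alpha'(s_i)\quad(i\text{ odd}),$$
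which on each interval is $\delta'$-close to a minimizing geodesic of constant speed. The restrictions of $\alpha,\mu,\alpha'$ to one or two adjacent intervals, affinely rescaled, are within $\delta'$ of $\mathcal E$.

Use Step 2 with $F=f^cF'\cup f^{c+w}F'$. Cutting at the even division points gives $\alpha\Rightarrow_w\mu$. Cutting at the odd ones gives $\mu\Rightarrow_w\alpha'$. ∎

## 6. Dragging orbits along towers

For an open set $V\subset M$ and $\ell\ge1$, consider the open set
$$\{x\in V\cap f^{-\ell}V:\ f^jx\notin\overline V\text{ for }0<j<\ell\}.$$
A component $T$ of this set is the *base* of a *tower over $V$* of *height* $\ell$, with *levels* $T,fT,\dots,f^{\ell-1}T$. Since $\ell$ is the first return time to $V$, all levels of all towers are pairwise disjoint.

**Proposition 6.1.** *Let $f$ be a cut map and let $V$ and $U\ni p$ be open. Suppose the union $U^+$ of $U$ and all towers over $V$ that meet $U$ is hitting.*

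*Let $\gamma_i$ be a finite generic family of paths to $p$, starting on distinct periodic orbits other than $\{p\}$. Suppose $\gamma_i[0,\frac12]$ lies in the base of a tower of height $\ell_i$, and $f^{j_i}\gamma_i[\frac14,1]\subset U$ for some $0\le j_i<\ell_i$.*

*Then there is $g\in\mathrm{Ham}(M)$, with $g(p)=p$ and $g(V)=V$, such that:*

- *$gfg^{-1}=hf$ for a cheap $h\in\mathrm{Ham}_c(V)$;*
- *$U$ is hitting for $gfg^{-1}$;*
- *$g$ maps each path $f^{j_i}\gamma_i$ into $U$.*

We regard $gfg^{-1}$ as a cut map using $g\pi$. The homeomorphism of $X$ and its $V$-films are then unchanged.

*Proof.* Given maps $g_T\in\mathrm{Ham}_c(T)$ on finitely many bases, define $g=f^jg_Tf^{-j}$ on the level $f^jT$, and $g=\mathrm{id}$ elsewhere. This map preserves $V$ and every level. In $gfg^{-1}f^{-1}$ the intermediate levels cancel, leaving
$$gfg^{-1}f^{-1}=\Big(\prod_Tg_T\Big)\Big(\prod_Tf^{\ell(T)}g_Tf^{-\ell(T)}\Big)^{-1}\in\mathrm{Ham}_c(V).$$
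This is cheap if the $g_T$ are. We make two conjugations of this form.

**The paths.** Slide $\gamma_i$ along itself into $\gamma_i[\frac14,1]$, moving only parameters in $[0,\frac13]$. This motion is generated by a Hamiltonian vanishing on the arc. Cutting it off close to $\gamma_i[0,\frac13]$ makes it cheap. By genericity, its copies on the levels meet none of the paths $f^{j_{i'}}\gamma_{i'}$, except that the $j_i$-th copy acts on $f^{j_i}\gamma_i$.

This conjugation preserves the towers and $U^+$. So we may assume that the union $Z$ of $p$ and the paths $f^{j_i}\gamma_i$ lies in $U$. The second conjugation will fix $Z$.

**Protecting part of $U$.** Choose finitely many towers meeting $U$, with bases $T_a$ and heights $\ell_a$, such that $U\cup\bigcup T_a$ is hitting. Remove $\bigcup_{0\le j<\ell_a}f^{-j}Z$ from $T_a$. This preserves connectedness and the hitting property.

Inside what remains, choose connected relatively compact open sets $T_a'$ such that $U\cup\bigcup T'_a$ is hitting and each
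$$D_a=T'_a\cap\bigcup_{0\le j<\ell_a}f^{-j}U$$
is nonempty. By Lemma 2.1 we may take their boundaries negligible. Put
$$T'=\bigcup T_a',\qquad D=\bigcup D_a,\qquad U_0=U\setminus\bigcup_a\bigcup_{0\le j<\ell_a}f^j\overline{T_a'}.$$

Call $O\subset T'$ *sufficient* if $U_0\cup O$ is hitting. The set $T'$ is sufficient: an orbit missing it visits $U$ infinitely often and the removed sets only finitely often. It is enough to move a sufficient set into $D$ by a cheap element of $\mathrm{Ham}_c(T')$. The associated $g$ then fixes $U_0$ and sends a point of every orbit into $U$.

**Cutting into cubes.** Every open sufficient set contains finitely many disjoint closed Darboux cubes, with arbitrarily small rational sides, whose interiors form a sufficient set. To see this, first shrink it to a relatively compact sufficient set with smooth boundary. Off a countable union of hypersurfaces, this is a disjoint union of small open Darboux cubes. Apply Lemma 2.1 to the hypersurfaces, use compactness, and shrink the cubes slightly.

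There are also open sufficient sets of arbitrarily small volume. Periodic points have measure zero, so Rokhlin's lemma gives an open set of small volume whose iterates cover all but a set of small volume. Adding a small neighbourhood of the latter gives an open hitting set $O_0$ of small volume. If $U_0\cup T'$ meets every $L$ consecutive orbit points, then $T'\cap\bigcup_{0\le j<L}f^jO_0$ is sufficient.

We can therefore choose disjoint *source* cubes, whose interiors form a sufficient set, with total volume less than $\frac12\min_a\operatorname{vol}D_a$. In each $D_a$ choose disjoint *target* cubes with rational sides, missing the sources and of greater total volume.

**Transport.** The complement of all these cubes in $T_a'$ is connected. For each cube, choose a point just above its top face in its Darboux chart. For each source and target in $T'_a$, choose a Hamiltonian isotopy of this complement that takes a neighbourhood of the first point to a neighbourhood of the second and ends as a translation in the two charts.

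Subdivide all the cubes into cells of one common, sufficiently small side. Slightly shrunken source cells can be moved into target cells one at a time. Lift a topmost remaining cell out of its source, translate it to the chosen point, and apply the chosen isotopy. Then translate it over a target column and lower it into the lowest free place. Each motion avoids all the other shrunken cells, so it extends to a Hamiltonian isotopy fixing them. Thus any compact subset of the open source cells can be moved into $D$.

By Lemma 2.1, a small $\theta\in\mathrm{Ham}_c(T')$ makes the cell boundaries negligible. Some such compact subset then has sufficient image under $\theta$. Composing the transport with $\theta^{-1}$ gives $\psi\in\mathrm{Ham}_c(T')$ with $\psi^{-1}D$ sufficient.

**Making the transport cheap.** Let $H_t$ generate an isotopy $\psi_t$ in $T'$ ending at $\psi$. Choose tiny disjoint cubes $Q_i\subset\psi^{-1}D$ with sufficient union and centres $x_i$. Choose cutoffs $0\le\chi_i\le1$, equal to one near $Q_i$, with tiny disjoint supports. The Hamiltonian
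$$\sum_i(\chi_i\circ\psi_t^{-1})\,\big(H_t-H_t(\psi_tx_i)\big)$$
has the same flow as $H_t$ on the $Q_i$, and its sup norm is arbitrarily small. ∎

## 7. Proof of Proposition 3.1

Let $(f,B)$ be good with constant $m$. We make four modifications. Each is left multiplication by a cheap element of $\mathrm{Ham}_c(B)$.

### Step 1: making $B'$ hitting

The paths in (G3) and their images under $f$ lie in $B$. By (∗), they can be made generic without losing $\gamma\Rightarrow_k\gamma$. Here and below we omit the orbit $\{p\}$, for which the constant path serves. Reparametrize so that $\gamma[\frac14,1]\subset B'$.

The set $C(f,B)$ is a tower of height one over $B$ that meets $B'$. Apply Proposition 6.1 with $V=B$ and $U=B'$, and rename the result $f$. Now $(f,B)$ is still $m$-flexible, the paths in (G3) lie in $B'$, and $B'$ meets every $L$ consecutive points of each orbit, for some $L$.

Fix the constants
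$$m_1=(8m+5)m,\qquad \ell_0=15m^2+L,\qquad L_1=(4m+3)L+\ell_0,\qquad m'=\Psi(m_1,L_1).$$
Let $\mathcal P$ be the finite set of periodic orbits, other than $\{p\}$, of period $k<15m'^2$. Call such an orbit *short* if $k<15m^2$, and *long* otherwise. Long orbits have $k\ge m_1+m+1$. In both realizations below we use Corollary 4.2(a) to keep $\mathcal P$ unchanged.

### Step 2: creating channels to $p$

By flexibility, each $x\in X$ has a $B$-film of length $2m+1$, with $\gamma_j$ running from $f^jx$ to $p$, such that:

- $\gamma_0$ and $\gamma_{2m+1}$ are constant on $[0,\frac34]$;
- $\gamma_m$ and $\gamma_{m+1}=f\gamma_m$ equal $p$ on $[\frac14,1]$.

For $x$ lying in $B'$, let $\ell(x)$ be the least $\ell\ge2m+1$ with $f^\ell x$ in $B'$. Then $\ell(x)\le2m+L\le\ell_0$. We list three kinds of films.

- Choose finitely many points $x_a\in\Omega$, integers $\ell_a\in[2m+1,\ell_0]$, and balls $O_a\ni x_a$ contained in $B'\cap f^{-\ell_a}B'$, with hitting union. List the above film for each $x_a$.
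- For each long orbit, choose a point $x$ over it lying in $B'$, and list its film. Note that $\ell(x)\le k$.
- For each short orbit, with its path $\gamma\subset B'$, list a film from $f^{k-n}\gamma$ to $\gamma$ of length $n=\min(k,m)$. It exists by (G3) if $k\le m$, and by (G1) otherwise.

Realize these as films of length $2m+1$, obtaining $f_1$. Put $C_1=C(f_1,B')$. By Corollary 4.2, $(f_1,B)$ is $m_1$-flexible, and $B'$ meets every $(4m+3)L$ consecutive points of each orbit.

Let $H_a$ be the component of $x_a$ in $B'\cap f_1^{-\ell_a}B'$. By Corollary 4.2(d), $\bigcup H_a$ is hitting. By (R2), $H_a$ contains $\beta^a[0,\frac34]$, so $f_1^mH_a$ meets $C_1$.

For each orbit in $\mathcal P$, (R2) also gives a path $\gamma$ from a point $x$ over it to $p$, and integers $0\le j<\ell\le\min(k,\ell_0)$, such that
$$\gamma[0,\tfrac34]\subset B'\cap f_1^{-\ell}B',\qquad f_1^j\gamma[\tfrac14,1]\subset C_1.\tag{1}$$
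For a long orbit, take the realized path, with $j=m$ and $\ell=\ell(x)$. Both $\gamma[0,\frac34]$ and $f_1^k\gamma[0,\frac34]$ then lie in a prescribed simply connected neighbourhood $N_x\subset X$ of $x$ that lies in $B'$.

For a short orbit, take the realized path pulled back $k-n$ steps, with $j=0$ and $\ell=k$. Both it and its $k$-th iterate are close to the old path, so $f_1^k\gamma\sim_{B'}\gamma$. A reparametrization gives (1).

Perturb all these paths so that they are generic for $f_1$. We claim that each belongs to a closed $B$-film $\gamma=\gamma_0,\dots,\gamma_k=\gamma$ for $f_1$ with
$$\gamma_i=f_1^i\gamma\quad(0\le i\le k-e),\qquad \gamma_i=f_1^i\gamma\ \text{ on }[0,\tfrac34]\quad(0\le i<k),\tag{2}$$
where $e=1$ for short orbits and $e=m_1$ for long ones.

For short orbits this was just shown. For a long orbit, modify $\gamma|_{[3/4,1]}$ near its initial end, within $N_x$, so that it starts at $f_1^k\gamma(\frac34)$. Flexibility gives a film of length $m_1$ from $f_1^{k-m_1}\gamma|_{[3/4,1]}$ to this path. Concatenate it with the iterates of $\gamma|_{[0,3/4]}$. The final path differs from $\gamma$ only on an initial interval that both map into $N_x$, so it is $\sim_B\gamma$. This proves the claim.

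### Step 3: constructing towers

Let $Z\subset B'$ be the projection of the union of the arcs $\gamma[0,\frac34]$ and $f_1^j\gamma[\frac34,1]$ from (1). We construct an open set $V$ with $Z\subset V\subset B'$ such that, for $f_1$:

- **(V1)** $V$ meets every $L_1$ consecutive points of each orbit;
- **(V2)** $C_1$, together with the towers over $V$ that meet it, is hitting;
- **(V3)** each $\gamma[0,\frac12]$ lies in the base of a tower of height $\ell$.

In this step we work in $M$. The levels of any set $E$ with an assigned height $\ell$ are $E,\dots,f_1^{\ell-1}E$.

*Disjoint pieces.* Take small balls around the initial points $x$ in (1), contained in $B'\cap f_1^{-\ell}B'$ and assigned the heights $\ell$. Since $\ell\le k$, all their closed levels can be made pairwise disjoint. Call these balls *special*.

Every orbit outside $\mathcal P$, other than $\{p\}$, meets some $H_a$ and has no period at most $\ell_0$. So it meets a ball in $H_a$ whose levels, for the height $\ell_a$, are disjoint. By compactness we obtain a finite list of balls $Q_i$, with the special ones first, such that $C_1\cup\bigcup Q_i$ is hitting. By Lemma 2.1, assume their boundaries are negligible.

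Inductively, let $Q_i'$ be the set of points of $Q_i$ whose levels miss the closed levels of all earlier $Q'_{i'}$. These sets are open and have negligible boundaries, and all their levels are disjoint. The special balls are unchanged. An orbit avoiding $C_1$ visits $\bigcup Q_i$ infinitely often. It therefore visits some $\overline{Q'_i}$ infinitely often, and so meets $Q'_i$.

Choose finitely many components $W_b$ of the $Q'_i$, including the special balls, such that $C_1\cup\bigcup W_b$ is hitting. Write $\ell_b$ for their heights.

*Connecting the pieces to $C_1$.* For special $W_b$, put $\alpha_b=\gamma[0,\frac12]$. Otherwise choose an arc $\alpha_b$ in the corresponding $H_a$, from $W_b$ to $f_1^{-m}C_1$. Choose these new arcs in general position, so that all their iterates are disjoint from one another and from the iterates of the paths in (1). Then all levels of all the $\alpha_b$ are disjoint, and the non-base levels miss $Z$.

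Remove from $W_b$ each point whose $i$-th iterate, for some $0\le i<\ell_b$,

- lies in a level $f_1^{i'}\alpha_{b'}$ with $(b',i')\ne(b,i)$, or
- lies in $Z$, with $i>0$.

The removed points lie on finitely many arcs disjoint from $\alpha_b$. So the remainder $W_b'$ is open and connected, and meets $\alpha_b$.

The union $C_1\cup\bigcup W_b'$ is still hitting. Indeed, each orbit in $\mathcal P$ retains its point $x$, and $p\in C_1$. Every other orbit visits the removed arcs only finitely often.

Choose compact connected sets in $W_b'$ that meet $\alpha_b$ and, together with $C_1$, are hitting. Let $T_b$ be a small connected open neighbourhood of the union of this compact set and $\alpha_b$. Then:

- the levels of the $\overline{T_b}$ are pairwise disjoint, and the non-base levels miss $Z$;
- $\overline{T_b}\subset B'\cap f_1^{-\ell_b}B'$;
- some level of $T_b$ meets $C_1$.

Define
$$V=B'\setminus\bigcup_b\ \bigcup_{0<i<\ell_b}f_1^i\overline{T_b}.$$
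Disjointness of the levels shows that $\overline{T_b}$ and $f_1^{\ell_b}\overline{T_b}$ lie in $V$. The intermediate levels of $T_b$ are open and miss $V$, so they miss $\overline V$. Thus $T_b$ lies in the base of a tower of height $\ell_b$, which proves (V2) and (V3).

A point of $B'\setminus V$ has one of its $\ell_0$ preceding iterates in some $\overline{T_b}\subset V$. This proves (V1).

### Step 4: passing from $B$-films to $V$-films

Apply Proposition 5.1 to $f_1,B,V$, with constants $m_1,L_1$. Add to its list the last $e$ steps of each closed film (2). Realize the combined list, obtaining $f_2$. Then $(f_2,V)$ is $m'$-flexible. Put $C_2=C(f_2,B')$. From now on $\Delta_q$ and $F_q$ refer to this realization.

Property (V2) holds for $f_2$ and $C_2$. To see this, apply Corollary 4.2(d) to $C_1$ and the $T_b$, with $q=\ell_0$. Prescribe the point $p\in C_1$ and, for each $b$, a point of $T_b$ together with one of its first $\ell_b$ iterates that lies in $C_1$, both chosen outside $\Delta_q$.

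Fix an orbit in $\mathcal P$. By (R2), there is a path $\beta$ from $x$ to $p$ with $f_2^i\beta$ close to $\gamma_i$ for $0\le i\le k$. The conditions in (R2) are open, so we can take these paths generic for $f_2$. By (1), (2) and (V3),
$$\beta[0,\tfrac12]\text{ lies in the base of an }f_2\text{-tower of height }\ell,\qquad f_2^j\beta[\tfrac14,1]\subset C_2.\tag{3}$$
When $\ell=k$, we use $\gamma_k=\gamma$ here to control the return to $V$. When $k=1$, we also use it to control $f_2\beta$.

We claim that $\lambda=f_2^j\beta$ has a $V$-film $\lambda\Rightarrow_k\lambda$ for $f_2$.

For a short orbit, $\gamma\subset Z\subset V$, and both $\beta$ and $f_2^k\beta$ are close to $\gamma$. So (∗) applies.

For a long orbit, fix in advance $s_+>\frac34$ with $\gamma[0,s_+]\subset V$. By (R2), both $\beta$ and $f_2^k\beta$ lie in $F_m$. Lemma 2.2 gives a path $\beta^*$ close to $\gamma$, lying in a compact subset of $X\setminus\Delta_m$ independent of $\kappa$, such that
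$$\beta^*=\beta\ \text{ on }[0,\tfrac34],\qquad \beta^*=f_2^k\beta\ \text{ on }[s_+,1].$$
By (∗), $f_2^k\beta\sim_V\beta^*$. Since $f_1^m\gamma[\frac34,1]\subset V$, (∗) also gives
$$f_2^m\beta^*=f_1^m\beta^*\sim_Vf_1^m\beta=\lambda.$$
Hence $\lambda\Rightarrow_{k-m}\beta^*\Rightarrow_m\lambda$, which proves the claim.

### Step 5: the final dragging

By (V2) for $f_2$ and by (3), Proposition 6.1 applies to $f_2$, $V$, $U=C_2$ and the paths $\beta$. It gives $f_3=gf_2g^{-1}=hf_2$ with $h\in\mathrm{Ham}_c(V)$.

Since $h$ preserves $B'$, we have $C(f_3,B')=C_2$. This set is hitting for $f_3$, which is (G2). The $V$-films are unchanged and $V\subset B'$, so $(f_3,B')$ is $m'$-flexible, which is (G1). Finally, the paths $\lambda$ now lie in $C_2$ and keep their closed films. They account for all orbits of period less than $15m'^2$ other than $\{p\}$, which is (G3).

Thus $(f_3,B')$ is good. This proves Proposition 3.1, and with it Theorems A and B. ∎
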